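\documentclass{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\wt}{\widetilde}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddc}{dd^c}

\begin{document}
\title[$L^2$-vanishing for K\"ahler manifolds with large fundamental group]
{$L^2$-vanishing for compact K\"ahler manifolds\\ with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold whose universal cover contains no compact
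analytic subset of positive dimension. We prove that the $L^2$-Betti numbers of
$X$ vanish outside the middle degree. The manifold need not be projective, its
K\"ahler classes need not vanish on $\pi_2(X)$, and $\pi_1(X)$ need not be linear
or residually finite. The result contains the K\"ahler cases of the conjectures of
Singer and of Hopf--Thurston. The proof constructs plurisubharmonic functions
with poles along the diagonal of $(\wt X\times\wt X)/\pi_1(X)$, and applies a
Bochner identity for Gysin maps to the divisor that resolves these poles.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $X$ be a connected compact K\"ahler manifold of dimension $n\geq1$, and let
$\wt X\to X$ be a connected Galois covering with group $\Gamma$. We write
$H^k_{(2)}(\wt X)$ for its reduced $L^2$-cohomology and $b^{(2)}_k$ for the
$\Gamma$-dimension of this space. We prove the following vanishing theorem.

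\begin{Theorem}[Theorem \ref{t:large}]\label{t:main}
If $\wt X$ is large, then $H^k_{(2)}(\wt X)=0$ for all $k\neq n$.
\end{Theorem}

The hypothesis goes back to Koll\'ar \cite{Ko} and Campana \cite{Ca}:

\begin{Definition}
Call a point of $\wt X$ \emph{good} if it lies on no irreducible compact analytic
subset of positive dimension.
\begin{enumerate}
\item $\wt X$ is \emph{large} if all its points are good.
\item $\wt X$ is \emph{generically large} if almost all its points are good, in the
sense of Lebesgue measure. This holds if a very general point is good.
\end{enumerate}
One says that $X$ has \emph{large fundamental group} if its universal cover is large.
\end{Definition}

Singer's conjecture predicts that the $L^2$-cohomology of the universal cover of
a closed aspherical manifold lies in the middle degree \cite[Ch.~11]{Lu}. In real
dimension $2n$ it implies the Hopf--Thurston inequality $(-1)^n\chi\geq0$. An
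aspherical K\"ahler manifold has large fundamental group, because its K\"ahler form
is exact on the universal cover. Liu--Maxim--Wang \cite{LMW} and Arapura--Wang
\cite{AW} proposed that, for projective manifolds, largeness alone should imply the
inequality; see \cite[Conj.~1.2]{DW}. Largeness is a much weaker condition. It
passes to any manifold with a finite map to $X$, and it holds whenever $\wt X$ is
Stein. Theorem \ref{t:main} shows that it suffices for the full $L^2$-vanishing,
for all compact K\"ahler manifolds.

\begin{Corollary}\label{c:main}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with large fundamental group.
\begin{enumerate}
\item We have $(-1)^n\chi(X)\geq0$, and $(-1)^{n-p}\chi(X,\Omega^p_X)\geq0$ for every $p$.
\item Let $X_i\to X$ be the coverings given by a decreasing sequence of normal
subgroups of finite index in $\pi_1(X)$ with trivial intersection. Then
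$b_k(X_i)/\deg(X_i/X)\to0$ for $k\neq n$.
\end{enumerate}
\end{Corollary}

\subsection{Generically large coverings}
Theorem \ref{t:main} fails for generically large coverings, as one sees by blowing
up a point on a threefold. What remains true is that all cohomology above the
middle degree is detected on proper subvarieties.

\begin{Definition}\label{d:vanish}
A class $a\in H^k_{(2)}(\wt X)$ \emph{vanishes on subvarieties} if
$f^*a=0$ in $H^k_{(2)}(Y\times_X\wt X)$ for every non-surjective holomorphic map
$f\colon Y\to X$ from a connected compact complex manifold.
\end{Definition}

\begin{Theorem}\label{t:generic}
Let $\wt X$ be generically large and let $k>n$. Then any class in
$H^k_{(2)}(\wt X)$ that vanishes on subvarieties is zero.
\end{Theorem}

Theorem \ref{t:main} follows from this by induction on the dimension. Forms of type
$(n,q)$ vanish on subvarieties for trivial reasons. So Theorem \ref{t:generic} also
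gives the inequality $\chi(X,K_X)\geq0$ conjectured by Koll\'ar
\cite[18.12.1]{Ko}, for any compact K\"ahler manifold with a generically large covering.

\subsection{Comparison with previous results}
Gromov \cite{Gr} proved $L^2$-vanishing when the K\"ahler form has a bounded
primitive on $\wt X$. Jost--Zuo \cite{JZ} and Cao--Xavier \cite{CX} allowed
primitives of linear growth, which covers non-positive sectional curvature. These
arguments start from a primitive of the K\"ahler form, and largeness does not
provide one.

A second line of work uses linear representations of $\pi_1(X)$, for projective
$X$. Di Cerbo--Lombardi \cite{DL} proved the vanishing when the Albanese map is
semismall and $\pi_1(X)$ is residually finite. Extending \cite{AW}, Deng--Wang
\cite{DW} showed that a large linear representation over any field forces every
perverse sheaf to have non-negative Euler characteristic. They also proved
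Koll\'ar's conjecture in the linear case \cite{DW2}. Their results rely on
non-abelian Hodge theory and are, to our knowledge, the closest to ours in the
literature. We remove linearity and projectivity, but we treat only constant
coefficients.

Two recent preprints are also relevant. Singer's conjecture in real dimension four
is proved in \cite{O1}, and \cite{O2} constructs a projective fourfold whose
universal cover is large but not Stein. Our proof makes no use of holomorphic convexity.

\subsection{Strategy}
The manifold $Z=(\wt X\times\wt X)/\Gamma$ is an infinite covering of $X\times X$,
and it contains the diagonal $\Delta\cong X$ as a compact submanifold. Let
$\omega_1,\omega_2$ be the pullbacks to $Z$ of a K\"ahler form on $X$. A non-zero
class in $H^k_{(2)}(\wt X)$ yields a closed $L^2$-form $\pi$ on $Z$ with
$\int_\Delta\pi\neq0$. For the metric $\eps\omega_1+\omega_2$, its squared norm is a
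constant times $\eps^{k-n}$. If $k>n$, we therefore get a contradiction from any
positive lower bound for this norm that is independent of $\eps$.

To find one, we construct a function with a pole of fixed size along $\Delta$ that
is plurisubharmonic with respect to $\eps\omega_1+\omega_2$. This is possible because $Z$ has
infinite volume. It is a transcendental version of the use of highly vanishing
sections on coverings by Koll\'ar \cite{Ko} and Napier--Ramachandran \cite{NR}. We
then regularise by Demailly's method \cite{De92} and resolve the poles to a
compact divisor $F$.

The main difficulty is that the function has other poles, which depend on $\eps$. In
\S\ref{s:poles} we obtain two facts about them. The volume of $F$ stays bounded, and
after a Legendre transform in the sense of Kiselman \cite{Ki}, no pole other than
$\Delta$ dominates $X$. In \S\ref{s:hodge} we show that the norm of $\pi$ controls
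its restriction to $F$, up to a Gysin class. This class can itself be controlled
once the poles have large codimension, which we arrange by passing to
$Z\times\PP^N$. The calculus of restriction and Gysin maps used here is modelled on
that of Guill\'en--Navarro Aznar \cite{GN} for degenerations. In \S\ref{s:proof} we
combine these estimates.

\section{A closed $L^2$-form that detects the diagonal}

\subsection{Setup}\label{s:setup}
We fix a K\"ahler form $\omega$ on $X$. A form and its pullbacks are denoted by the
same letter, and cohomology has real coefficients. We put
$\ddc=\frac{i}{2\pi}\partial\bar\partial$. For a closed real $(1,1)$-form $g$, a
quasi-psh function $u$ is \emph{$g$-psh} if $g+\ddc u\geq0$. Its Lelong number
$\nu(u,z)$ is the largest $\nu$ with $u\leq\nu\log|\cdot-z|^2+O(1)$ near $z$. On a
connected covering of a compact manifold, $\varrho\geq0$ denotes a smooth proper
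function with bounded gradient and Hessian, obtained by smoothing the distance to a point.

On a complete K\"ahler manifold $(W,\theta)$, reduced $L^2$-cohomology is the space
of closed $L^2$-forms modulo the closure of $dC_c^\infty$. We identify it with the
space of harmonic $L^2$-forms. The operators $L=\theta\wedge{}$, $\Lambda$ and $*$
act on it, and the Hodge and Lefschetz decompositions hold \cite[\S1]{Gr}. Let
$\eta$ be a real $(1,1)$-form with eigenvalues $\lambda_i$ at a point. In a
diagonalising unitary frame we have \cite[VI.5]{De}
\begin{equation}\label{eq:eigen}
[\Lambda,\eta]\,dz_I\wedge d\bar z_J=
\Big(\sum_i\lambda_i-\sum_{i\in I}\lambda_i-\sum_{i\in J}\lambda_i\Big)dz_I\wedge d\bar z_J.
\end{equation}
It follows that for a fixed form $y$,
\begin{equation}\label{eq:variation}
\tfrac{d}{ds}\big|_{s=0}\;|y|^2_{\theta+s\eta}\,dV_{\theta+s\eta}
=\langle[\Lambda,\eta]y,y\rangle_\theta\,dV_\theta .
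\end{equation}

We recall why the pullback in Definition \ref{d:vanish} makes sense. Call a form on
a covering of a compact manifold \emph{tame} if all its Sobolev norms are finite. By
elliptic regularity, the $L^2$-norm of a harmonic form bounds each of its Sobolev
norms. By Sobolev embedding, pullback along $Y\times_X\wt X\to\wt X$ is continuous on
tame forms. By the spectral theorem for the Laplacian, a closed tame form has class
zero exactly when it is a limit, in all Sobolev norms, of differentials of tame forms.
So pullback of tame forms makes $H^k_{(2)}$ a functor. Pullback along a modification
is injective on it, because it preserves $\int a\wedge *a$.

\subsection{The kernel form}
Let $Z=(\wt X\times\wt X)/\Gamma$, for the diagonal action, and let $\Delta\subseteq Z$
be the image of the diagonal. The projections $p_1,p_2\colon Z\to X$ are flat bundles
with fibre $\wt X$. Put $\omega_i=p_i^*\omega$. We write points of $Z$ as $(x,y)$.

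\begin{Proposition}\label{p:kernel}
Suppose that a non-zero class in $H^k_{(2)}(\wt X)$ vanishes on subvarieties. Then
there is a smooth closed $L^2$-form $\pi$ on $Z$ with the following properties.
\begin{enumerate}
\item It has degree $2n-k$ in $x$ and degree $k$ in $y$.
\item We have $\int_\Delta\pi=\int_\Delta\omega_2^n$.
\item Let $j\colon Y\to Z$ be a holomorphic map from a connected compact complex
manifold such that $p_2\circ j$ is not surjective. Then $j^*\pi$ is exact.
\end{enumerate}
\end{Proposition}

\begin{proof}
The harmonic forms that vanish on subvarieties make up a closed $\Gamma$-invariant
subspace of the $L^2$-forms. Let $P$ be the orthogonal projection onto it. Choose a
compactly supported form $a_0$ with $a:=Pa_0\neq0$. For $(c_\sigma)\in\ell^2\Gamma$ we then have
\begin{equation}\label{eq:bessel}
\textstyle\|\sum_\sigma c_\sigma\sigma^*a\|\leq\|\sum_\sigma c_\sigma\sigma^*a_0\|\leq C\|(c_\sigma)\|_{\ell^2}.
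\end{equation}
On $\wt X\times\wt X$ put
\[\pi=\sum_{\sigma\in\Gamma}(\sigma^*{*a})(x)\wedge(\sigma^*a)(y).\]
As $a$ is tame, the sum converges locally uniformly with all derivatives. It is closed
and $\Gamma$-invariant, so it descends to $Z$. By \eqref{eq:bessel},
$\int_{\wt X}|\pi(x,y)|^2dx\leq C\sum_\sigma|\sigma^*a(y)|^2$. Integrating over a
fundamental domain in $y$ shows that $\pi$ is $L^2$ on $Z$. Moreover
$\int_\Delta\pi=\int_{\wt X}*a\wedge a\neq0$, which gives (2) after rescaling $\pi$.

For (3), let $\wt Y\to Y$ be the pullback of $\wt X\times\wt X\to Z$, with its
equivariant maps $j_1,j_2\colon\wt Y\to\wt X$. For a closed form $\eta$ on $Y$ of
complementary degree,
\[\int_Yj^*\pi\wedge\eta=\int_{\wt Y}j_1^*(*a)\wedge j_2^*a\wedge\eta=0,\]
since $j_2^*a$ has class zero and $j_1^*(*a)\wedge\eta$ is closed and $L^2$. Now use
Poincar\'e duality on $Y$.
\end{proof}

\section{Poles along the diagonal}\label{s:poles}

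\begin{Definition}
A \emph{pole datum} on a complex manifold $M$ consists of:
\begin{enumerate}
\item a proper modification $\mu\colon W\to M$ with $W$ smooth;
\item a divisor $F=\sum a_jF_j$ on $W$, with real $a_j>0$ and compact simple normal
crossing support, such that $\mu$ maps $W\setminus F$ isomorphically onto $M\setminus\mu(F)$;
\item a compactly supported quasi-psh function $\varphi$ on $M$ such that
$\Phi:=[F]-\ddc\mu^*\varphi$ is a smooth form.
\end{enumerate}
We write $\int_F=\sum a_j\int_{F_j}$. The form $\Phi$ has compact support, and
$\int_F\eta=\int_W\Phi\wedge\eta$ for every smooth closed form $\eta$ on $W$.
\end{Definition}

In this section $\wt X$ is generically large. In particular $\wt X$ and $Z$ have
infinite volume. Let $\omega_{\PP}$ be the Fubini--Study form on $\PP^N\supseteq\C^N$.
Our aim is the following result.

\begin{Theorem}\label{t:poles}
Let $N\geq1$. There are positive constants $\eps_0,A_1,A_2,c_1,C_1$, with $A_2\geq 1$, such that
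for each $0<\eps\leq\eps_0$ there is a pole datum on $Z\times\PP^N$ with the following
properties. Put $\gamma=A_1(\eps\omega_1+\omega_{\PP})+A_2\omega_2$.
\begin{enumerate}
\item The form $\gamma-\Phi$ is K\"ahler, and $\int_F(2\gamma-\Phi)^{2n+N-1}\leq C_1$.
\item Each $\mu(F_j)$ has the form $V\times\{0\}$, where $V=\Delta$ or $p_2(V)\neq X$.
\item We have $\int_F\omega_2^n\wedge(-\Phi)^{n+N-1}\geq c_1$.
\end{enumerate}
\end{Theorem}

Besides Bedford--Taylor theory \cite{BT}, we use a theorem of Di Nezza--Trapani
\cite{DT}. If $u$ is a locally bounded $g$-psh function on a manifold of dimension $m$, and
$f\geq u$ is smooth, then
\begin{equation}\label{eq:contact}
(g+\ddc u)^m=(g+\ddc f)^m\quad\text{as measures on }\{u=f\}.
\end{equation}
They state this on compact K\"ahler manifolds. The local form follows by absorbing a
potential of $g$ and extending $u$ and $f$ from a small ball to $\PP^m$.

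\subsection{Regularisation on coverings}
We need Demailly's regularisation with control at infinity and a bound for the mass of the poles.

\begin{Proposition}\label{p:reg}
Let $(M,g)$ be a connected covering of a compact K\"ahler manifold of dimension $m$.
Let $u_0,u$ be $g$-psh functions on $M$ such that, for some constant $C$,
\[u_0\leq0,\qquad v_0:=\int_{\{u_0<0\}}g^m<\infty,\qquad u_0-C\leq u\leq C.\]
Let $0<\delta<1$ and $\gamma=(1+\delta)g$. Then there is a pole datum on $M$ such that:
\begin{enumerate}
\item $\gamma-\Phi$ is K\"ahler;
\item $\mu(F)\subseteq\{u=-\infty\}$, and $\nu(\varphi,z)\geq\nu(u,z)-\delta$ for all $z$;
\item $\sum_{i=0}^{m-1}\int_F\gamma^i\wedge(\gamma-\Phi)^{m-1-i}\leq(1+\delta)^mv_0+\delta$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1: Bergman kernels.} We follow \cite[\S3]{De92}. Lift a finite atlas of the
compact quotient to get coordinate balls $B_j=\{|z_j|<3\}$ on $M$. We may assume that
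the charts extend to larger balls, that the unit balls cover $M$, and that
$g=\ddc q_j$ for uniformly bounded potentials $q_j$. For an integer $k\geq1$, let
$K_j=\sum_i|f_i|^2$, where $(f_i)$ is an orthonormal basis of the holomorphic functions on
$B_j$ for the weight $e^{-k(u+q_j)}$. Put $w_j=\log K_j-kq_j$.

The Ohsawa--Takegoshi theorem and the mean value inequality give
\begin{equation}\label{eq:bergman}
ku(z)-C'\leq w_j(z)\leq k\sup_{B(z,r)}u+kC'-2m\log r\qquad(|z_j|\leq2,\ 0<r<1).
\end{equation}
By H\"ormander's estimate, shrinking $B_j$ to a neighbourhood of $z$ of fixed size
changes $K_j(z)$ by a factor that is bounded independently of the psh weight. As
$q_j-q_l$ is pluriharmonic, we get $|w_j-w_l|\leq C'$ where $|z_j|,|z_l|\leq2$. Here $C'$
does not depend on $j$, $l$ or $k$.

Let $ku_k(z)$ be the regularised maximum \cite[I.5.18]{De} of the functions
$w_j-(C'+1)|z_j|^2$, over those $j$ with $|z_j(z)|<2$. Near $|z_j|=2$, the $j$-th
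function is dominated by one with $|z_l|<1$ and does not contribute. Hence $u_k$ is
$(1+O(1/k))g$-psh. By \eqref{eq:bergman}, it is bounded above, $u_k\geq u-O(1)$, and
$\nu(u_k,z)\geq\nu(u,z)-m/k$. Fix $k\geq m/\delta$ so large that $u_k$ is $(1+\delta/4)g$-psh.

\emph{Step 2: cutting off.} The volume of $\{u_0<0\}$ in the $j$-th chart tends to zero
as $j\to\infty$. By compactness of psh functions, $u_0$ tends to zero in
$L^1_{\rm loc}$ in these charts. By \cite[Thm.~0.2(2)]{DK}, $e^{-ku_0}$ then tends to $1$
in $L^1(B_j)$. Since $u\geq u_0-C$ and $K_j\geq(\int_{B_j}e^{-k(u+q_j)})^{-1}$, there is a
constant $b$ with $|u_k|\leq b$ outside a compact set $K_0$.

Let $\kappa$ be a slowly varying function of $\varrho$ which is $(\delta/4)g$-psh, equals
$-b-3$ near $K_0$, and equals $b+3$ outside a compact set. Outside $K_0$, replace $u_k$ by
the regularised maximum of $u_k$ and $\kappa$. After subtracting $b+3$ we obtain a compactly
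supported $(1+\delta/4)g$-psh function $\varphi\geq u_0-O(1)$.

The functions $f_i$ generate the multiplier ideal of the weight $e^{-ku}$, which is
coherent. Its zero set is compact and lies in $\{u=-\infty\}$. Let $\mu\colon W\to M$ be a
log resolution of this ideal, and let $kF$ be its divisor on $W$. If $s$ is a local
equation of $kF$, then $\sum_i|f_i/s|^2$ is positive. It is locally bounded by the
maximum principle, and hence smooth. So $(\mu,F,\varphi)$ is a pole datum. It satisfies
(2), and $h:=\gamma-\Phi\geq\delta g/2$.

\emph{Step 3: the mass.} Choose $b'>\sup\varphi$ and put $w=\max(u_0,\varphi-b')$. Then
$v=w-\varphi$ is bounded, so it extends to an $h$-psh function on $W$. Put $T=h+\ddc v$
and $K=\{u_0=0\}\setminus F$. Off $F$ we have $T=\gamma+\ddc w$ and $w\leq0$, with equality
on $K$. Apply \eqref{eq:contact} to the forms $(1+s)\gamma$ for $s\geq0$ and compare
coefficients. This gives $T^j\wedge\gamma^{m-j}=\gamma^m$ on $K$.

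We claim that
\begin{equation}\label{eq:balance}
e_j:=\int_{W\setminus K}T^j\wedge\gamma^{m-j}
=(1+\delta)^mv_0+\int_W(h^j-\gamma^j)\wedge\gamma^{m-j}.
\end{equation}
This is clear for $j=0$. Assume it for all $i<j$, so that these $e_i$ are finite. Let
$\chi_R$ be cutoff functions of $\varrho/R$ increasing to $1$. For large $R$, the form
$\ddc\chi_R=O(1/R)$ is supported where $\varphi=0$ and $h=\gamma$, and there $v$ vanishes on $K$. Therefore
\[\int_W\chi_R(T^j-h^j)\wedge\gamma^{m-j}
=\sum_{i<j}\int_Wv\,\ddc\chi_R\wedge T^i\wedge\gamma^{m-1-i}
=O\Big(\frac1R\sum_{i<j}e_i\Big).\]
Letting $R\to\infty$ proves \eqref{eq:balance}. As $e_m\geq0$, we get
$\int_W(\gamma^m-h^m)\leq(1+\delta)^mv_0$. The left hand side is the sum in (3).

Finally, there is an effective exceptional divisor $F_0$ with $-F_0$ relatively ample.
Let $s_0$ be its canonical section, and choose a metric on $\mathcal O(F_0)$ with
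relatively negative curvature and with $|s_0|=1$ outside a compact set. Adding a
sufficiently small multiple of $\log|s_0|^2$ to $\varphi$ achieves (1) and preserves (2) and (3).
\end{proof}

The next lemma is a standard lower bound for the contribution of an isolated pole.

\begin{Lemma}\label{l:mult}
Consider a pole datum on a K\"ahler manifold $(M,\gamma)$ of dimension $d$, with
$\gamma-\Phi\geq0$. Let $z$ be an isolated point of $\mu(F)$, and let $F_z$ be the part of
$F$ over $z$. Then $\int_{F_z}(-\Phi)^{d-1}\geq\nu(\varphi,z)^d$.
\end{Lemma}

\begin{proof}
After further blow-ups, the ideal of $z$ defines a divisor $E$ on $W$. Put
$\nu=\nu(\varphi,z)$. Then $F_z\geq\nu E$, and both $-F_z$ and $-E$ are nef over $z$. Hence
\[F_z\cdot(-F_z)^{d-1}-\nu^d=(F_z-\nu E)\cdot\sum_{i=0}^{d-1}(-F_z)^i(-\nu E)^{d-1-i}\geq0.\qedhere\]
\end{proof}

\subsection{An envelope with small support}
Put $g_\eps=\eps\omega_1+\omega_2$. Near the diagonal of $X\times X$, choose a smooth map
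$(x,y)\mapsto\xi(x,y)\in T_yX$ which is holomorphic in $x$, with $\xi(y,y)=0$ and
$d_x\xi(y,y)=\mathrm{id}$. It exists locally, and one glues by a partition of unity in
$y$. Put $\rho=|\xi|^2_\omega$. For small $r_1$, the set $U=\{\rho<r_1\}$ is a relatively
compact neighbourhood of $\Delta$ in $Z$, and $\xi$ identifies the fibres of $p_2|_U$ with balls.
Locally $\rho$ is the squared norm of the holomorphic vector $z(x)-z(y)$ for a smooth
hermitian metric, so $\log\rho$ is quasi-psh.

\begin{Proposition}\label{p:envelope}
There is $0<c<1$ such that for each $0<\eps\leq c^2$ there is a $g_\eps$-psh function
$\psi\leq0$ on $Z$, with $\psi\leq c\log\rho+O(1)$ near $\Delta$ and
\begin{equation}\label{eq:sharp}
\int_{\{\psi<0\}}g_\eps^{2n}\leq(1+2^{-n-1})\binom{2n}{n}c^n\int_X\omega^n.
\end{equation}
\end{Proposition}

The precise constant matters: it will leave no room for a second pole of size $c/2$ on a
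general fibre of $p_2$.

\begin{proof}
Fix a smooth concave non-decreasing function $\chi\colon\R\to\R$, with $\chi'=1$ near
$-\infty$ and $\chi=0$ on $[\log(r_1/2),\infty)$. For $\tau>0$, let
$f_\tau=\chi(\log(\rho+\tau))$, extended by zero outside $U$. There is a constant $A$,
independent of $\tau$, such that
\[\sigma_\tau:=A(\omega_1+\omega_2)+\ddc f_\tau\geq\omega_1 .\]
Enlarging $A$, we may assume $A\geq1$. Let $\psi_\tau$ be the largest $g_\eps$-psh function
below $cf_\tau$. It is bounded. By balayage \cite{BT}, its Monge--Amp\`ere measure is
carried by $\{\psi_\tau=cf_\tau\}$.

For small $s>0$, the function $-s\varrho$ is $g_\eps$-psh and the set
$\{\psi_\tau<-s\varrho\}$ is relatively compact. Apply the comparison principle on this set
and let $s\to0$. Together with \eqref{eq:contact}, this gives
\begin{equation}\label{eq:vol}
\int_{\{\psi_\tau<0\}}g_\eps^{2n}\leq\int_{\{\psi_\tau<0\}}(g_\eps+\ddc\psi_\tau)^{2n}
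=\int_{S_\tau}(g_\eps+c\,\ddc f_\tau)^{2n},
\end{equation}
where $S_\tau=\{\psi_\tau=cf_\tau<0\}\subseteq U$. On $S_\tau$ we have
$g_\eps+c\,\ddc f_\tau\geq0$, because a $g_\eps$-psh function touches $cf_\tau$ from below. We
split the last integral at a small level $\rho=r_0$. The error terms below may depend on
$r_0$. They are uniform in $\eps\leq c^2$ and in small $\tau$.

On $S_\tau\cap\{\rho\leq r_0\}$, we use $g_\eps+c\,\ddc f_\tau\leq\omega_2+c\sigma_\tau$.
By Stokes' theorem, the integrals of the non-negative forms
$\omega_2^j\wedge\sigma_\tau^{2n-j}$ over $U$ do not depend on $\tau$. Since
$\omega_2^{n+1}=0$, this part contributes at most
\[\binom{2n}{n}c^n\int_{\{\rho\leq r_0\}}\omega_2^n\wedge\sigma_\tau^n+O(c^{n+1}).\]
On a fibre of $p_2$ in this region, $\sigma_\tau\leq\ddc(A'|\xi|^2+\log(|\xi|^2+\tau))$, with
$A'$ independent of $r_0$. So the integral of $\sigma_\tau^n$ over the fibre is at most $(1+A'r_0)^n$.

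On $S_\tau\cap\{\rho>r_0\}$, write $g_\eps+c\,\ddc f_\tau=\omega_2+c\eta$. The form
$\eta=(\eps/c)\omega_1+\ddc f_\tau$ is uniformly bounded, so the integrand is
$\binom{2n}{n}c^n\omega_2^n\wedge\eta^n+O(c^{n+1})$. The restriction of $\eta$ to a fibre of
$p_2$ is semipositive at points of $S_\tau$. As $\chi$ is concave, $\chi(\log|\xi|^2)$ is
superharmonic on every punctured complex line through $\xi=0$. Hence the smallest
eigenvalue of $\eta$ on the fibre is at most $O(c)+O(\tau)$. This part therefore
contributes $O(c^{n+1})+O(\tau)$.

Choose first $r_0$ and then $c$ small. The upper limit of \eqref{eq:vol} as $\tau\to0$ is
then at most the right hand side of \eqref{eq:sharp}. The functions $\psi_\tau$ decrease
to a function $\psi\leq c\chi(\log\rho)$ which satisfies \eqref{eq:sharp}. Since $Z$ has
infinite volume, $\psi$ is not identically $-\infty$.
\end{proof}

\subsection{The other poles that dominate $X$}
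Fix $c$, $\eps$ and $\psi$ as in Proposition \ref{p:envelope}.

\begin{Lemma}\label{l:other}
Let $V\neq\Delta$ be an irreducible compact analytic subset of $Z$ with $p_2(V)=X$.
\begin{enumerate}
\item Both $p_1$ and $p_2$ are local isomorphisms $V\to X$ at a general point of $V$.
\item The generic Lelong number of $\psi$ along $V$ is less than $c/2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take $(x,y)\in V$ with $y$ good. The fibre of $p_1|_V$ through this point is a compact
analytic subset of $\wt X$ through $y$, so the point is isolated in it. Thus
$n\leq\dim V=\dim p_1(V)\leq n$, which gives (1).

Suppose that (2) fails. For almost every $y$, the point $y$ is good, and by (1) there is
a good point $x\neq y$ with $(x,y)\in V$. Consider $\psi_y=\psi(\cdot,y)$ on $\wt X$, and put
$v(y)=\int_{\{\psi_y<0\}}(\eps\omega)^n$. By \eqref{eq:sharp} and Fubini's theorem,
\begin{equation}\label{eq:fubini}
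\int_Xv(y)\,\omega^n\leq(1+2^{-n-1})c^n\int_X\omega^n.
\end{equation}
In particular, for almost every $y$, the number $v(y)$ is finite and $\psi_y$ is
$\eps\omega$-psh. Its Lelong numbers at $y$ and $x$ are at least $c$ and $c/2$.

Apply Proposition \ref{p:reg} on $(\wt X,\eps\omega)$ with $u=u_0=\psi_y$ and $\delta<c/2$.
The good points $x$ and $y$ lie in the compact analytic set $\mu(F)$, so they are
isolated in it. By Lemma \ref{l:mult},
\[(c-\delta)^n+(c/2-\delta)^n\leq(1+\delta)^nv(y)+\delta .\]
Letting $\delta\to0$ gives $v(y)\geq(1+2^{-n})c^n$. This contradicts \eqref{eq:fubini}.
\end{proof}

We now remove these poles by Kiselman's transform. We take it in the variable $y$ only,
so that it costs no multiple of $\omega_1$.

\begin{Lemma}\label{l:attenuate}
There is a constant $A_0\geq1$, independent of $\eps$, and an
$(\eps\omega_1+A_0\omega_2)$-psh function $u$ on $Z$ with the following properties.
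\begin{enumerate}
\item We have $\psi-C\leq u\leq C$ for some $C$, and $\nu(u,z)\geq c/2$ for $z\in\Delta$.
\item The only irreducible compact analytic set $V\subseteq\{u=-\infty\}$ with $p_2(V)=X$ is $\Delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take finitely many coordinate balls $B_j=\{|y_j|<3\}$ in $X$ whose unit balls cover $X$,
with $\omega=\ddc q_j$ and $q_j$ bounded. Identify $p_2^{-1}(B_j)$ with $\wt X\times B_j$.
For $|y_j|<2$ and $0<r<1/2$, put
\begin{align*}
M_j(x,y,r)&=\sup\{\psi(x,y')+q_j(y'):|y_j(y')-y_j(y)|\leq r\},\\
u_j(x,y)&=\inf_{0<r<1/2}\big(M_j(x,y,r)-\tfrac c2\log r^2\big)-q_j(y).
\end{align*}
After adding a local potential of $\eps\omega_1$, the function $M_j(x,y,|\zeta|)$ is psh in
$(x,y,\zeta)$. So $u_j\geq\psi$ is $g_\eps$-psh, by Kiselman's minimum principle \cite{Ki}.
It is bounded above.

The coordinate changes are bi-Lipschitz. Hence $|u_j-u_l|\leq C_0$ where both are defined,
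for a constant $C_0>0$ that depends only on the atlas. Put
$u=\max_j(u_j-C_0|y_j|^2)$, over those $j$ with $|y_j|<2$. Near $|y_j|=2$, the $j$-th term
is dominated by another one. Thus $u$ is $(\eps\omega_1+A_0\omega_2)$-psh, with $A_0$
depending only on the atlas. Taking $r=\sqrt\rho$ gives $u\leq\frac c2\log\rho+O(1)$ near
$\Delta$. This proves (1).

Let $V\neq\Delta$ be as in (2). By Lemma \ref{l:other}(1), near a general point $V$ is a
graph $y=v(x)$. On it, $u_j=-\infty$ for a suitable $j$. For each $x$, the function
$M_j(x,v(x),r)-\frac c2\log r^2$ is convex in $\log r$ and is not bounded below as $r\to0$.
It is therefore non-decreasing in $r$, and so it is bounded above uniformly in $x$ and
$r$. This means that $\psi(x,y)\leq\frac c2\log|y-v(x)|^2+O(1)$, contrary to Lemma \ref{l:other}(2).
\end{proof}

\subsection{Passing to $Z\times\PP^N$}
\begin{proof}[Proof of Theorem \ref{t:poles}]
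Put $\eps_0=c^2$. The function $\ell(w)=\log(|w|^2/(1+|w|^2))\leq0$ is $\omega_{\PP}$-psh
on $\PP^N$, and its only pole is $0$. Apply Proposition \ref{p:reg} on $Z\times\PP^N$, with
$g=\eps\omega_1+A_0\omega_2+\omega_{\PP}$ and $\delta=c/4$, to the functions
$\max(\psi,\ell)$ and $\max(u,\ell)$. The first one vanishes outside
$\{\psi<0\}\times\PP^N$. By \eqref{eq:sharp}, the $g$-volume of this set is bounded
independently of $\eps$. Expanding $(\gamma+(\gamma-\Phi))^{2n+N-1}$ now gives (1).

We have $\mu(F)\subseteq\{u=-\infty\}\times\{0\}$, so (2) follows from Lemma \ref{l:attenuate}.

For general $y\in X$, the pole datum restricts to a pole datum on the fibre
$\wt X\times\PP^N$ over $y$. By (2), its divisor $F_y$ lies over a single point. At that
point $\varphi$ has Lelong number at least $c/4$. By Lemma \ref{l:mult},
$\int_{F_y}(-\Phi)^{n+N-1}\geq(c/4)^{n+N}$. Integrating over $y$ gives (3).
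\end{proof}

\section{Hodge theory on the polar divisor}\label{s:hodge}

From now on $N=(4n+1)^2$ and $m=2n+N$. In this section we fix a pole datum on
$Z\times\PP^N$ with $\mu(F)\subseteq Z\times\{0\}$. We also fix a K\"ahler form $G$ on
$X\times X\times\PP^N$ such that, on $W$,
\begin{equation}\label{eq:room}
\theta:=G-\Phi\ \text{ is K\"ahler}\qquad\text{and}\qquad G\leq2\theta .
\end{equation}
Then $\theta$ is complete and $-\theta\leq\Phi\leq\theta$. Consider the Hilbert spaces of
$\theta$-harmonic forms
\[H_0=H^*_{(2)}(W),\qquad H_1=\bigoplus_jH^*(F_j),\qquad H_2=\bigoplus_{j<l}H^*(F_j\cap F_l).\]
In both the scalar products and the Poincar\'e pairings, we weight $F_j$ by $a_j$ and
$F_j\cap F_l$ by $a_ja_l$. Let $r\colon H_0\to H_1$ be the restriction, and define
$r_1\colon H_1\to H_2$ by $(r_1\beta)_{jl}=\beta_l-\beta_j$. Let $\iota\colon H_1\to H_0$ and
$\iota_1\colon H_2\to H_1$ be their transposes for the Poincar\'e pairings. These are
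weighted Gysin maps, and they do not depend on the metric. We will prove:

\begin{Theorem}\label{t:restrict}
Let $\pi$ be a smooth closed $L^2$-form of degree $2n$ on $Z\times\PP^N$. Then there is
$\beta\in H_1$ of degree $2n-2$ such that
\[\|r\pi-r\iota\beta\|\leq\sqrt m\,\|\pi\|_G\qquad\text{and}\qquad\|\beta\|\leq\|r\iota\beta\|.\]
Here $\|\pi\|_G$ is the $L^2$-norm on $Z\times\PP^N$ for the metric $G$.
\end{Theorem}

The constants do not depend on the pole datum, and this is what we need in \S\ref{s:proof}.

\subsection{K\"ahler identities for restriction and Gysin maps}
The four maps commute with $L$. They satisfy
\begin{equation}\label{eq:relations}
\iota\iota_1=0,\qquad\iota r=\Phi\ \text{ on }H_0,\qquad r\iota+\iota_1r_1=\Phi\ \text{ on }H_1,
\end{equation}
where $\Phi$ acts by cup product. The first relation is the transpose of $r_1r=0$. The
second holds because $\int_F\eta=\int_W\Phi\wedge\eta$ for closed $\eta$. For the third, write
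$i_{jl}\colon F_j\cap F_l\to F_l$ for the inclusion. By transversality and the
self-intersection formula,
\[(r\iota\beta)_l=a_l[F_l]\beta_l+\sum_{j\neq l}a_j\,i_{jl*}\beta_j
=\Phi\beta_l-\sum_{j\neq l}a_j\,i_{jl*}(\beta_l-\beta_j),\]
and the last sum is $(\iota_1r_1\beta)_l$. Below, an upper star on these four maps denotes
the Hilbert space adjoint.

\begin{Lemma}\label{l:identities}
We have
\[\iota^*=r\Lambda-\Lambda r,\qquad r=\iota^*L-L\iota^*,\qquad r^*=\Lambda\iota-\iota\Lambda,\]
and the same identities hold for $r_1$ and $\iota_1$. Consequently, for $y\in H_0$,
\begin{equation}\label{eq:bochner}
\langle[\Lambda,\Phi]y,y\rangle=\|ry\|^2-\|\iota^*y\|^2 .
\end{equation}
\end{Lemma}

\begin{proof}
The argument is the same for both pairs. Say that $r$ restricts from dimension $d$ to
dimension $d-1$. Then $\iota^*=*^{-1}r\,*$. Let $x$ be primitive of degree $i$, put
$l=d-i$, and let $0\leq j\leq l$. Writing $J$ for the Weil operator, we have the standard formulas
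\[\Lambda L^jx=j(l-j+1)L^{j-1}x,\qquad *L^jx=(-1)^{i(i+1)/2}\tfrac{j!}{(l-j)!}L^{l-j}Jx .\]
Since $L^{l+1}rx=0$, we can write $rx=y_0+Ly_1$ with $y_0,y_1$ primitive. The formulas
apply to $y_0$ with $(i,l-1)$ in place of $(i,l)$, and to $y_1$ with $(i-2,l+1)$. As $r$
commutes with $J$, they give
\[*^{-1}r*L^jx=jL^{j-1}y_0-(l-j+1)L^jy_1=(r\Lambda-\Lambda r)L^jx .\]
This proves the first identity. Its commutator with $L$ is the second, because
$[\Lambda,L]$ acts as the dimension minus the degree. The third is the adjoint of the
second. Finally, on $H_0$,
\[[\Lambda,\Phi]=(\Lambda\iota-\iota\Lambda)r+\iota(\Lambda r-r\Lambda)=r^*r-\iota\iota^*.\qedhere\]
\end{proof}

For harmonic $y$, the forms $Ly$ and $\Lambda y$ are harmonic too. So the left hand side
of \eqref{eq:bochner} equals the integral of the corresponding pointwise expression.

\subsection{The restriction estimate}
\begin{Lemma}\label{l:monotone}
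The distance in $H_0$ from the class of $\mu^*\pi$ to $\iota(H_1)$ is at most $\|\pi\|_G$.
\end{Lemma}

\begin{proof}
For $0<s\leq1$, the form $\theta_s=G-s\Phi=(1-s)G+s\theta$ is K\"ahler and quasi-isometric
to $\theta$. Lemma \ref{l:identities} holds for it as well. Let $E(s)$ be the minimum of
$\|y\|^2_{\theta_s}$ over the closed $L^2$-forms $y$ of degree $2n$ whose class lies in
$\mu^*\pi+\iota(H_1)$. This set of forms does not depend on $s$, so $E$ is continuous.

The minimiser $y_s$ is $\theta_s$-harmonic and satisfies $\iota^*y_s=0$. Use it as a
competitor for nearby values of $s$. By \eqref{eq:variation} and \eqref{eq:bochner},
\[\limsup_{s'\downarrow s}\frac{E(s')-E(s)}{s'-s}\leq-\langle[\Lambda,\Phi]y_s,y_s\rangle=-\|ry_s\|^2\leq0 .\]
Hence $E(1)\leq E(s)$. Since $\theta_s\geq(1-s)G$, we also have
\[E(s)\leq\|\mu^*\pi\|_{\theta_s}^2\leq(1-s)^{-2n}\int_W\mu^*(|\pi|_G^2)\,\frac{\theta_s^m}{m!}.\]
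As $\Phi$ has compact support, the right hand side tends to $\|\pi\|_G^2$ when $s\to0$.
\end{proof}

The next lemma is the reason for the factor $\PP^N$.

\begin{Lemma}\label{l:gysin}
Let $\beta\in H_1$ have degree $2n-2$, and suppose that $\iota_1^*\beta=0$. Then
$\|\beta\|\leq\|r\iota\beta\|$.
\end{Lemma}

\begin{proof}
By Lemma \ref{l:identities}, $\iota_1^*L\beta=r_1\beta$. Using \eqref{eq:relations} and
$\Phi=G-\theta$, we get
\[-\langle r\iota\beta,L\beta\rangle=\|L\beta\|^2-\langle G\beta,L\beta\rangle+\|r_1\beta\|^2 .\]
Hence $\|r\iota\beta\|\geq\|L\beta\|-\|G\beta\|$. Each $F_j$ has dimension $m-1$, so
\[\|L\beta\|^2=\|\Lambda\beta\|^2+(N+1)\|\beta\|^2\geq(4n+1)^2\|\beta\|^2.\]
On the other hand, $F_j$ maps to $Z\times\{0\}$, so $G|_{F_j}$ has rank at most $2n$. By
\eqref{eq:room}, its eigenvalues lie in $[0,2]$. Thus $\|G\beta\|\leq4n\|\beta\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:restrict}]
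Write the class of $\mu^*\pi$ as $y+\iota\beta$ with $\iota^*y=0$. Since $\iota\iota_1=0$, we
can choose $\beta$ with $\iota_1^*\beta=0$. Lemma \ref{l:gysin} then gives the second
inequality. By \eqref{eq:eigen}, the operator $[\Lambda,\Phi]$ has pointwise norm at most
$m$. So \eqref{eq:bochner} and Lemma \ref{l:monotone} give
$\|ry\|^2\leq m\|y\|^2\leq m\|\pi\|_G^2$, which is the first.
\end{proof}

\section{The vanishing theorems}\label{s:proof}

\subsection{Generically large coverings}
\begin{proof}[Proof of Theorem \ref{t:generic}]
Suppose that a non-zero class of degree $k>n$ vanishes on subvarieties. Let $\pi$ be the
form of Proposition \ref{p:kernel}, pulled back to $Z\times\PP^N$. For $\eps\leq\eps_0$,
take the pole datum of Theorem \ref{t:poles}. For a parameter $t\geq1$, put
\[\theta_0=2\gamma-\Phi,\qquad G=2\gamma+t\omega_2,\qquad\theta=G-\Phi=\theta_0+t\omega_2 .\]
Since $\gamma-\Phi>0$, condition \eqref{eq:room} holds, and we have $\omega_2\leq\theta_0$
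and $-\theta_0\leq\Phi\leq\theta_0$. In the rest of the proof, $C$ denotes constants
independent of $\eps$ and $t$.

By Proposition \ref{p:kernel}(1), the squared norm of $\pi$ on $Z$ for a metric
$\alpha_1\omega_1+\alpha_2\omega_2$ is proportional to $(\alpha_1/\alpha_2)^{k-n}$. Hence
$\|\pi\|_G^2\leq C\eps$.

Next, $r\pi$ is the class of $\omega_2^n$ in $H_1$. On the components over
$\Delta\times\{0\}$, this follows from Proposition \ref{p:kernel}(2). By Theorem
\ref{t:poles}(2), the other components do not dominate $X$. On them $\omega_2^n$ vanishes,
and $\pi$ is exact by Proposition \ref{p:kernel}(3).

Put $q=n+N-1$, so that $\dim F=q+n$. Since $\omega_2^{n+1}=0$, Theorem \ref{t:poles}(1) gives
\[\int_F\theta^{q+n}\leq Ct^n,\qquad\int_F\theta_0^{q+1}\wedge\theta^{n-1}\leq Ct^{n-1}.\]
We deduce the following bounds for $L^2$-norms on $F$ with respect to $\theta$:
\begin{equation}\label{eq:norms}
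\|\omega_2^n\|^2\leq Ct^{-n},\qquad\|\Phi^q\|^2\leq Ct^n,\qquad\|\Phi^{q+1}\|^2\leq Ct^{n-1}.
\end{equation}
The first two hold because $0\leq\omega_2\leq\theta/t$ and $\pm\Phi\leq\theta$. For the
third, let $\lambda_i\in(0,1]$ be the eigenvalues of $\theta_0$ with respect to $\theta$ at
a point of $F_j$. In a diagonalising frame, $|\Phi_{i\bar l}|\leq\sqrt{\lambda_i\lambda_l}$.
Therefore
\[|\Phi^{q+1}|^2\,\theta^{q+n}\leq C\sum_{|I|=q+1}\prod_{i\in I}\lambda_i\;\theta^{q+n}
\leq C\,\theta_0^{q+1}\wedge\theta^{n-1}.\]

Let $\beta$ be as in Theorem \ref{t:restrict}. Then
\[\|r\pi-r\iota\beta\|\leq C\sqrt\eps,\qquad
\|\beta\|\leq\|r\pi\|+C\sqrt\eps\leq C(t^{-n/2}+\sqrt\eps).\]
We also have
$\int_Fr\iota\beta\wedge\Phi^q=\int_W\iota\beta\wedge\Phi^{q+1}=\int_F\beta\wedge\Phi^{q+1}$.
By Theorem \ref{t:poles}(3), the Cauchy--Schwarz inequality and \eqref{eq:norms},
\begin{align*}
c_1\leq\Big|\int_Fr\pi\wedge\Phi^q\Big|
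&\leq\Big|\int_F(r\pi-r\iota\beta)\wedge\Phi^q\Big|+\Big|\int_F\beta\wedge\Phi^{q+1}\Big|\\
&\leq Ct^{n/2}\sqrt\eps+Ct^{-1/2}.
\end{align*}
This is false if we first choose $t$ large and then $\eps$ small.
\end{proof}

\subsection{Proof of the main theorem}
\begin{Theorem}\label{t:large}
Let $X$ be a connected compact K\"ahler manifold of dimension $n$, and let $\wt X\to X$ be a
large Galois covering. Then $H^k_{(2)}(\wt X)=0$ for $k\neq n$.
\end{Theorem}

\begin{proof}
Using the Hodge star, we may assume that $k>n$. Let $a\in H^k_{(2)}(\wt X)$. We show that
$f^*a=0$ for every holomorphic map $f\colon Y\to X$ from a connected compact complex
manifold, by induction on $d=\dim f(Y)$. The theorem is the case $f=\mathrm{id}$. The
claim is trivial for $d=0$.

Let $d\geq1$, and let $S\to f(Y)$ be a resolution by a compact K\"ahler manifold. Let
$\wt S$ be a connected component of $S\times_X\wt X$. It is a Galois covering of $S$. An
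irreducible compact analytic subset of $\wt S$ maps to a point of $\wt X$. If it has
positive dimension, it therefore lies in the locus where $\wt S\to\wt X$ is not an
immersion. So $\wt S$ is generically large. By the induction hypothesis, the pullback of
$a$ to $\wt S$ vanishes on subvarieties. As $k>d$, it is zero by Theorem \ref{t:generic}.

Now choose a modification $Y'\to Y$, with $Y'$ smooth, such that $Y'\to X$ factors through
$S$. Then $a$ pulls back to zero over $Y'$, and hence over $Y$ by \S\ref{s:setup}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Let $h^{p,q}_{(2)}$ be the $\Gamma$-dimension of the space of harmonic $L^2$-forms of type
$(p,q)$ on $\wt X$. Atiyah's index theorem \cite{At} says that
\[\chi(X)=\sum_k(-1)^kb_k^{(2)},\qquad\chi(X,\Omega_X^p)=\sum_q(-1)^qh^{p,q}_{(2)}.\]
By Theorem \ref{t:large} for the universal cover, $(-1)^n\chi(X)=b^{(2)}_n$ and
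$(-1)^{n-p}\chi(X,\Omega^p_X)=h^{p,n-p}_{(2)}$. This proves (1). In the setting of (2),
L\"uck's approximation theorem \cite[Ch.~13]{Lu} says that $b_k(X_i)/\deg(X_i/X)$ tends to
$b_k^{(2)}$, which is zero for $k\neq n$.
\end{proof}

Koll\'ar's inequality follows in the same way. Let $\wt X$ be generically large. A form
of type $(n,q)$ pulls back to zero along any holomorphic map of rank less than $n$.
Applying Theorem \ref{t:generic} to real and imaginary parts gives $h^{n,q}_{(2)}=0$ for
$q>0$. Hence $\chi(X,K_X)=h^{n,0}_{(2)}\geq0$.

\end{document}
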